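\documentclass[12pt, a4paper, oneside]{amsart}
\usepackage[a4paper, margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainth}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}

\title{Spectral controllability of the wave equation in generic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
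We prove that in a generic smooth bounded domain $\Omega\subset\R^d$, $d\geq2$, a control acting on a compact set $K$ during time $T$ can produce an eigenmode, or any other nonzero analytic wave, only if every ray longer than $T+2\diam\Omega$ meets $K$. Thus, up to an arbitrarily small enlargement of the control region, spectral controllability is generically equivalent to the geometric control condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq2$, be a \emph{smooth domain}, that is, a bounded connected open set with $C^\infty$ boundary. Let $\{\varphi_j\}_{j\geq1}$ be a real orthonormal basis of Dirichlet eigenfunctions, $-\Delta\varphi_j=\lambda_j^2\varphi_j$ with $\lambda_j>0$. Put $\lambda_{-j}=-\lambda_j$ and $\varphi_{-j}=\varphi_j$. The \emph{eigenmodes} of $\Omega$ are the vector-valued exponentials
\[
e_j(t,x)=e^{i\lambda_jt}\varphi_j(x),\qquad j\in\mathbb Z\setminus\{0\},
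\]
and a \emph{free wave} is a sum $U=\sum a_je_j$ with $\sum\lambda_j^2|a_j|^2<\infty$.

Suppose that $f\in L^2(\R^{1+d})$ vanishes for $t\notin[0,T]$. The problem
\begin{equation}\label{eq:wave}
\Box u:=\partial_t^2u-\Delta u=f\ \text{ in }\R\times\Omega,\qquad u|_{\R\times\partial\Omega}=0,\qquad u=0\ \text{ for }t<0
\end{equation}
has a unique solution in $C(\R;H_0^1(\Omega))\cap C^1(\R;L^2(\Omega))$. By Duhamel's formula, for $t>T$ it coincides with the free wave whose coefficients are
\begin{equation}\label{eq:coeff}
a_j=\frac1{2i\lambda_j}\int_0^T\!\!\int_\Omega f\,\overline{e_j}\,dx\,dt .
\end{equation}

\begin{definition}
A free wave is \emph{reachable from a set $\omega$ in time $T$} if it is obtained in this way from some $f$ vanishing outside $[0,T]\times\omega$. The wave equation is \emph{exactly controllable} from $\omega$ in time $T$ if all free waves are reachable, and \emph{spectrally controllable} if all eigenmodes are reachable.
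\end{definition}

By \eqref{eq:coeff}, spectral controllability means that the system $\{e_j\}$ is minimal in $L^2((0,T)\times\omega)$: none of its elements lies in the closed span of the others. This point of view is developed in the book of Avdonin and Ivanov \cite{AI}.

Two neighbouring properties are well understood. Exact controllability is governed by the \emph{geometric control condition} of Bardos, Lebeau and Rauch \cite{BLR}, which requires all sufficiently long rays of geometric optics to meet $\omega$ (see also \cite{BG}). Approximate controllability needs no such condition. By Holmgren's theorem, the waves reachable from any nonempty open $\omega$ are dense once $T$ is large. The cost of the approximation was estimated by Lebeau \cite{Le}, Robbiano \cite{Ro}, and Laurent and L\'eautaud \cite{LL}.

Much less is known about which waves are actually reachable when geometric control fails. This problem goes back to the Hilbert uniqueness method of Lions \cite{Li}, and its first instance is spectral controllability. In several geometries with separated variables the answer is positive. Haraux \cite{Ha} treated a rectangle controlled from a strip. Allibert \cite{Al1, Al2} showed that on cylinders and on certain surfaces of revolution all waves with a sufficiently large radius of analyticity are reachable. The simplest example is the unit ball, controlled from a smaller concentric ball. Here the modes with different spherical harmonics are orthogonal on $\omega$, and each harmonic carries a simple sequence of frequencies with gaps tending to $\pi$. So the system $\{e_j\}$ is minimal for $T>2$, although many rays never meet $\omega$.

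For which control regions does spectral controllability hold when the domain has no symmetry? We are not aware of a published answer. We give one for generic domains, and for all control regions at once.

\section{Main result}

Fix a smooth domain $\Omega_*\subset\R^d$. Let $\X$ be the set of all $C^\infty$ embeddings $\Phi:\overline{\Omega_*}\to\R^d$. It is open in the Fr\'echet space $C^\infty(\overline{\Omega_*};\R^d)$, and hence is a Baire space. We write $\Omega_\Phi=\Phi(\Omega_*)$.

\begin{definition}
A free wave $\sum a_je_j$ is \emph{analytic} if $\sum|a_j|^2e^{2\varepsilon|\lambda_j|}<\infty$ for some $\varepsilon>0$.
\end{definition}

In particular, finite sums of eigenmodes are analytic. By a \emph{ray} we mean the projection to $\overline\Omega$ of a generalized bicharacteristic of $\Box$ in the sense of Melrose and Sj\"ostrand \cite{MS}. Thus a ray is a billiard trajectory of unit speed which may also touch the boundary or glide along it.

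\begin{mainth}\label{thm:main}
There is a residual set $\G\subset\X$ such that the following holds in $\Omega=\Omega_\Phi$ for every $\Phi\in\G$, every compact set $K\subset\overline\Omega$ and every $T>0$. If some nonzero analytic wave is reachable from $K$ in time $T$, then every ray of length greater than $T+2\diam\Omega$ meets $K$.

The same is true for $K\subset\partial\Omega$ and Dirichlet boundary controls of class $L^2$ supported in $[0,T]\times K$.
\end{mainth}

In a generic domain, then, one eigenmode is almost as hard to reach as all free waves. Below, neighbourhoods are relatively open subsets of $\overline\Omega$.

\begin{corollary}\label{cor:equiv}
Let $\Omega=\Omega_\Phi$ with $\Phi\in\G$, and let $K\subset\overline\Omega$ be compact. The following statements are equivalent (the time may depend on $\omega$):
\begin{enumerate}
\item from every neighbourhood $\omega$ of $K$ some nonzero analytic wave is reachable;
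\item the wave equation is spectrally controllable from every neighbourhood $\omega$ of $K$;
\item the wave equation is exactly controllable from every neighbourhood $\omega$ of $K$;
\item every neighbourhood $\omega$ of $K$ satisfies the geometric control condition.
\end{enumerate}
Moreover, if one eigenmode is reachable from $K$ in time $T$, then exact controllability holds from every neighbourhood of $K$ in any time greater than $T+2\diam\Omega$.
\end{corollary}

The example of the ball shows that genericity cannot be dropped. The next statement applies to domains arbitrarily close to a ball, and to control regions which fill all of $\Omega$ except a thin boundary layer.

\begin{corollary}\label{cor:convex}
Let $\Omega=\Omega_\Phi$, $\Phi\in\G$, be convex with positive principal curvatures. Let $\omega$ be open with $\overline\omega\subset\Omega$, and let $T>0$ be arbitrary. Then the closed span of $\{e_j\}$ in $L^2((0,T)\times\omega)$ does not change when finitely many elements are deleted. In particular, if $\rho_j\geq0$ and
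\begin{equation}\label{eq:obs}
\sum_j\rho_j|a_j|^2\leq\int_0^T\!\!\int_\omega\Big|\sum_ja_je_j\Big|^2dx\,dt
\end{equation}
for all finite sums, then $\rho_j=0$ for all $j$.
\end{corollary}

We do not know whether the additive loss of time is needed.

\smallskip
\noindent{\bf Question 1.} {\it Does Theorem~\ref{thm:main} remain true with $T$ in place of $T+2\diam\Omega$?}
\smallskip

For the proof we make a small dent in an analytic boundary, at a reflection point of a ray that misses $K$. The first front scattered by the dent carries an analytic singularity along a nearby ray, and no control on $K$ can cancel it. Section~\ref{sect:Prelim} collects the facts we need about rays, singularities and supports. In Section~\ref{sect:Proof} we reduce the theorem to a property of dented domains, which is established in Section~\ref{sect:Tech}.

\subsection{Notations}
The open ball with centre $x$ and radius $r$ is $B_r(x)$. The norm $\|\cdot\|$ is that of $L^2$, and $\WF_A$ is the analytic wave front set. Paths are polygonal. The relations $A\lesssim B$ and $A=O(B)$ mean that $|A|\leq CB$, where the dependence of $C$ is specified in Subsection~\ref{subs:constr}.

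\section{Preliminary results}\label{sect:Prelim}

\subsection{Rays}\label{subs:rays}
A ray defined on a compact interval is \emph{regular} if its endpoints lie in $\Omega$ and it meets $\partial\Omega$ finitely many times, always transversally. By the implicit function theorem, regular rays are stable. Namely, if we slightly change $\Phi$ and the position and velocity at one moment which is not a reflection, then the new ray is regular on the same interval and has the same number of reflections. The ray and its reflection points depend continuously on these data.

Let $\X_0$ be the set of those $\Phi\in\X$ for which the orders of contact of straight lines with $\partial\Omega_\Phi$ are bounded.

\begin{lemma}\label{lem:dense}
The embeddings $\Phi$ for which $\partial\Omega_\Phi$ is real-analytic are dense in $\X$. The set $\X_0$ is open and contains all of them.
\end{lemma}

\begin{proof}
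Approximate a defining function of $\Omega_\Phi$ by polynomials in the $C^\infty$ topology on a large ball. Near $\partial\Omega_\Phi$ their zero sets are analytic hypersurfaces, and they are normal graphs over $\partial\Omega_\Phi$ of functions tending to zero in $C^\infty$. Hence they are images of $\partial\Omega_\Phi$ under diffeomorphisms of $\R^d$ tending to the identity. This proves density.

The unit tangent vectors of $\partial\Omega_\Phi$ whose lines have contact of order at least $m$ form a compact set $E_m$, and the condition $E_m=\emptyset$ is open in $\Phi$. If the boundary is analytic, a line with contact of infinite order would lie entirely in it, which contradicts boundedness. So $\bigcap_mE_m=\emptyset$, and some $E_m$ is empty.
\end{proof}

\begin{proposition}\label{prop:rays}
Let $\Omega=\Omega_\Phi$ with $\Phi\in\X_0$.
\begin{enumerate}
\item Every ray defined on a compact interval is a uniform limit of regular rays.
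\item If $\omega$ is relatively open in $\overline\Omega$ and meets every ray of length $L$, then the wave equation is exactly controllable from $\omega$ in any time greater than $L$.
\end{enumerate}
\end{proposition}

Both statements are known. When there is no contact of infinite order, the generalized flow is well defined and continuous (see \cite{MS} and \cite[Section~24.3]{H}). On a given interval, almost every initial condition in $\Omega\times S^{d-1}$ generates a regular ray (see \cite[Chapter~6]{CFS}). Together these facts give (1). Part (2) is the theorem of Bardos, Lebeau and Rauch \cite{BLR}; see also \cite{LLTT}.

\subsection{Analytic singularities}
Let $\theta\in S^{d-1}$. We say that a distribution $w$ is \emph{singular at $(t,x,\theta)$} if $\WF_A(w)$ contains one of the two covectors $\pm(1,-\theta)$ over the point $(t,x)$. If a difference of two distributions is singular at $(t,x,\theta)$, then so is one of them.

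\begin{proposition}\label{prop:sing}
The following statements hold.
\begin{enumerate}
\item If $\Box w=0$ near $(t,x)$ and $w$ is not real-analytic near this point, then $w$ is singular at $(t,x,\theta)$ for some $\theta$.
\item If $\Box w=0$ near a segment $\{(t+s,x+s\theta):s\in I\}$, then $w$ is singular at $(t+s,x+s\theta,\theta)$ either for all $s\in I$ or for none.
\item Let $\gamma:I\to\overline\Omega$ be a regular ray, and let $\partial\Omega$ be real-analytic near its reflection points. Let $w\in C(\R;H_0^1(\Omega))\cap C^1(\R;L^2(\Omega))$ satisfy $\Box w=0$ in the intersection of $\R\times\Omega$ with a neighbourhood of the graph of $\gamma$. Then $w$ is singular at $(t,\gamma(t),\gamma'(t))$ either for all $t\in I$ with $\gamma(t)\in\Omega$ or for none.
\end{enumerate}
\end{proposition}

Part (1) is contained in \cite[Theorems~8.4.5 and~8.6.1]{H}, and part (2) is the interior propagation theorem \cite{H71}. Part (3) combines (2) with the theorem on transversal reflection of analytic singularities, for which we refer to Schapira \cite{Sc} and Sj\"ostrand \cite{Sj}. No propagation result for glancing rays will be used in the proof of Theorem~\ref{thm:main}.

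\subsection{Arrival times}
Let $W\subset\R^d$ be open. Suppose that $\Box w=0$ in $\R\times W$ and $w=0$ for $t<0$. The \emph{arrival time} of $w$ at $x\in W$ is
\[
\tau_w(x)=\inf\{t:(t,x)\in\supp w\}\in[0,+\infty].
\]
The next lemma is a form of the Holmgren--John uniqueness theorem.

\begin{lemma}\label{lem:lip}
If $x$ and $y$ are joined in $W$ by a path of length $\rho$, then $\tau_w(y)\geq\tau_w(x)-\rho$.
\end{lemma}

\begin{proof}
After subdividing the path, we may assume that $y\in B_R(x)\subset W$ and $\rho=|y-x|$. Let $t'<\tau_w(x)-\rho$. Choose $R'\in(\rho,R)$ with $t'+R'<\tau_w(x)$. Then $w$ vanishes near the closed axis of the double cone
\[
\{(t,z):|t-t'|+|z-x|<R'\}.
\]
Every characteristic hyperplane that meets this cone meets its axis. By \cite[Theorem~8.6.8]{H}, $w$ vanishes in the cone, and in particular near $(t',y)$.
\end{proof}

\subsection{Analytic waves}
It is convenient to express analyticity without eigenfunctions, through the bounds
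\begin{equation}\label{eq:bounds}
\|\partial_t^ku(t)\|\leq n^{k+1}k!\qquad\text{for all }t>T\text{ and }k\geq0 .
\end{equation}

\begin{lemma}\label{lem:analytic}
Every analytic wave satisfies \eqref{eq:bounds} for all large $n$. If $\Box u=0$ in $(T,\infty)\times\Omega$ and \eqref{eq:bounds} holds, then $u$ is real-analytic in $(T,\infty)\times\Omega$.
\end{lemma}

\begin{proof}
The first assertion follows from the inequality $|\lambda|^k\leq k!\,\varepsilon^{-k}e^{\varepsilon|\lambda|}$. For the second one, fix $t>T$ and put
\[
h(s,x)=\sum_{k\geq0}\frac{(is)^k}{k!}\,\partial_t^ku(t,x),\qquad |s|<\frac1{2n},\quad x\in\Omega .
\]
Then $\|h(s,\cdot)\|\leq2n$, and $h$ is harmonic because $\partial_t^{k+2}u=\Delta\partial_t^ku$. The interior estimates for harmonic functions, applied at $s=0$, give $|\partial_t^k\partial_x^\alpha u|\leq C^{k+|\alpha|+1}k!\,\alpha!$ on each compact subset of $\Omega$, with $C$ independent of $t$.
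\end{proof}

\subsection{Boundary controls}
Let $g\in L^2(\R\times\partial\Omega)$ be supported in $[0,T]\times K$. The problem $\Box u=0$, $u|_{\R\times\partial\Omega}=g$, $u=0$ for $t<0$, has a unique solution $u\in C(\R;L^2(\Omega))$ in the sense of transposition (see \cite{Li}). We say that $g$ reaches a free wave $U$ if $u=U$ for $t>T$.

\begin{lemma}\label{lem:boundary}
Suppose that $g$ reaches a nonzero analytic wave. Let $K'\subset\overline\Omega$ contain a neighbourhood of $K$, and let $T'>T$. Then some nonzero analytic wave is reachable from $K'$ in time $T'$.
\end{lemma}

\begin{proof}
Convolve $u$ and $U$ in time with a function $\psi\in C_c^\infty(0,T'-T)$, and call the results $\widetilde u$ and $\widetilde U$. The wave $\widetilde U$ is analytic, and it is nonzero for a suitable $\psi$. We have $\widetilde u\in C^\infty(\R;L^2)$ and $\Delta\widetilde u=\partial_t^2\widetilde u$. By elliptic regularity, away from $K$ the function $\widetilde u$ is smooth in $t$ with values in $H^2$ up to the boundary, and has zero trace.

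Take $\chi\in C^\infty(\overline\Omega)$ supported in $K'$ and equal to $1$ near $K$. Take a smooth function $\eta$ with $\eta(t)=0$ for $t\leq0$ and $\eta(t)=1$ for $t\geq T$. Put
\[
w=(1-\chi)\widetilde u+\chi\,\eta\,\widetilde U .
\]
Then $w$ has zero boundary values, vanishes for $t<0$, and equals $\widetilde U$ for $t>T'$. The function $\Box w$ belongs to $L^2$ and vanishes outside $[0,T']\times K'$.
\end{proof}

Since $K'$ and $T'$ can be taken arbitrarily close to $K$ and $T$, the second assertion of Theorem~\ref{thm:main} follows from the first one. From now on we consider only the problem \eqref{eq:wave}.

\section{Proof of Theorem \ref{thm:main}}\label{sect:Proof}

\subsection{The reformulation}
For a compact set $K\subset\R^d$, $T>0$ and $n\in\N$ we define two subsets of $\X$.

The set $\OO(K,T)$ consists of those $\Phi$ for which $\Omega_\Phi$ has a regular ray that misses $K$ and has length greater than $T+2\diam\Omega_\Phi$. It is open by the stability of regular rays.

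The set $\CC(K,T,n)$ consists of those $\Phi$ for which there is a function $f$ supported in $[0,T]\times K$, with $\|f\|\leq n$, such that the solution $u$ of \eqref{eq:wave} in $\Omega_\Phi$ satisfies \eqref{eq:bounds} and
\begin{equation}\label{eq:norm}
\int_T^{T+1}\|u(t)\|^2\,dt\geq1 .
\end{equation}
It is closed by Lemma~\ref{lem:closed} below.

\begin{proposition}\label{prop:nowhere}
The set $\OO(K,T)\cap\CC(K,T,n)$ is nowhere dense in $\X$.
\end{proposition}

We first deduce the main results from this proposition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Remove from $\X_0$ all the sets $\OO(K',T')\cap\CC(K',T',n)$, where $K'$ is a finite union of closed balls with rational centres and radii, $T'>0$ is rational, and $n\in\N$. The remaining set $\G$ is residual by Lemma~\ref{lem:dense} and Proposition~\ref{prop:nowhere}.

Let $\Phi\in\G$. Suppose that a nonzero analytic wave is reachable from $K$ in time $T$, while some ray of length $L>T+2\diam\Omega$ misses $K$. By Proposition~\ref{prop:rays}(1) we may assume that this ray is regular. Choose $K'\supset K$ and $T'>T$ as above so that the ray misses $K'$ and $L>T'+2\diam\Omega$. Then $\Phi\in\OO(K',T')$.

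A nonzero free wave cannot vanish on $(T',T'+1)\times\Omega$. So after multiplying the control by a constant we have \eqref{eq:norm} with $T'$ in place of $T$. By Lemma~\ref{lem:analytic}, $\Phi\in\CC(K',T',n)$ for large $n$. This contradicts the definition of $\G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are trivial, and $(4)\Rightarrow(3)$ is Proposition~\ref{prop:rays}(2). To obtain $(1)\Rightarrow(4)$, take a neighbourhood $\omega'$ of $K$ with $\overline{\omega'}\subset\omega$ and apply Theorem~\ref{thm:main} to $\overline{\omega'}$. The last assertion follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:rays}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
The geodesics of $\partial\Omega$ are gliding rays, and they never meet $\overline\omega$. So no nonzero finite sum of eigenmodes is reachable from $\omega$. By \eqref{eq:coeff}, a function in $L^2((0,T)\times\omega)$ which is orthogonal to all but finitely many $e_j$ is orthogonal to all of them. This is the first assertion. Finally, \eqref{eq:obs} implies that the distance from $e_k$ to the span of the other modes is at least $\sqrt{\rho_k}$. Hence $\rho_k=0$.
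\end{proof}

\subsection{Construction of the domain}\label{subs:constr}
Suppose that Proposition~\ref{prop:nowhere} fails. Since $\OO(K,T)$ is open and $\CC(K,T,n)$ is closed, their intersection then contains a nonempty open set $\UU$.

By Lemma~\ref{lem:distinct} below, some domain from $\UU$ has a regular ray as in the definition of $\OO(K,T)$ whose reflection points are pairwise distinct. This property is stable. By Lemma~\ref{lem:dense}, we may therefore assume that the domain, which we call $\Omega_0$, has real-analytic boundary.

The second reflection of the ray occurs at most $2\diam\Omega_0$ after its start. Shift the parameter so that this reflection happens at time $0$. We obtain a regular ray $\gamma$ that misses $K$, has its first reflection at some time $-b<0$, and ends at a time $S>T$. Put $x_0=\gamma(0)$. Then
\begin{equation}\label{eq:noreturn}
\gamma(s)\neq x_0\qquad\text{for }0<s\leq S .
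\end{equation}

Choose $\ell\in(0,S)$ so that there is no reflection in $(0,\ell]$, and write
\[
x_1=\gamma(\ell)=x_0+\ell\theta_0 .
\]
Fix $r\in(0,\ell)$ with $\overline{B_r(x_1)}\subset\Omega_0$.

The first reflection provides a shortcut. It is transversal, so for small $h\in(0,b)$ the chord joining $\gamma(-b-h)$ and $\gamma(-b+h)$ lies in $\Omega_0\setminus K$ and has length $2h-c$ with $c>0$. Fix such an $h$ and put $a=b+h$. Then for all small $s>0$
\begin{equation}\label{eq:short}
\gamma(-a)\text{ and }\gamma(-s)\text{ are joined in }\Omega_0\setminus K\text{ by a path of length at most }a-c .
\end{equation}

Now we make the dent. Take orthonormal coordinates $(x',x_d)$ centred at $x_0$ in which $\Omega_0$ is given near $x_0$ by $x_d>p(x')$. For small $\delta>0$, let $\kappa\not\equiv0$ be a smooth function supported in $\{|x'|<\delta\}$ with $0\leq\kappa<\delta$. Put
\[
\Omega_1=\Omega_0\setminus\{p(x')<x_d\leq p(x')+\kappa(x')\},\qquad P=\{p(x')<x_d<p(x')+\kappa(x')\}.
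\]
Thus $P$ is a nonempty open subset of $\Omega_0\setminus\Omega_1$. Let $\chi$ be a fixed cutoff function with small support which equals $1$ near $x_0$. If $\kappa$ is small in $C^\infty$, the map $(x',x_d)\mapsto(x',x_d+\chi(x)\kappa(x'))$ is a diffeomorphism close to the identity, and it takes $\Omega_0$ onto $\Omega_1$. Hence for every small $\delta$ we can choose $\kappa$ so that $\Omega_1$ is also a domain from $\UU$.

From now on, implicit constants and the required smallness of $\delta$ depend only on $K$, $T$, $\Omega_0$, $\gamma$, $\ell$, $r$ and $h$. They do not depend on $\kappa$ or on the control chosen below. We have
\begin{equation}\label{eq:dent}
\overline{\Omega_0\setminus\Omega_1}\subset B_{C_0\delta}(x_0),\qquad B_{C_0\delta}(x_0)\cap\big(K\cup\overline{B_r(x_1)}\big)=\emptyset
\end{equation}
for some constant $C_0$. Moreover, for $i=0,1$,
\begin{equation}\label{eq:join}
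\text{points of }\Omega_i\text{ within }O(\delta)\text{ of }x_0\text{ are joined in }\Omega_i\text{ by paths of length }O(\delta).
\end{equation}
Indeed, one can raise both points in the direction $x_d$ by a large multiple of $\delta$ and then join them by a segment.

\subsection{Properties of the scattered wave}\label{subs:prop}
Since $\UU\subset\CC(K,T,n)$, there is a control $f$ for $\Omega_1$ as in the definition of this set. For $i=0,1$, let $u_i$ be the solution of \eqref{eq:wave} in $\Omega_i$ with this same $f$. By Lemma~\ref{lem:analytic} and \eqref{eq:norm},
\begin{equation}\label{eq:u1}
u_1\text{ is real-analytic and not identically zero in }(T,\infty)\times\Omega_1 .
\end{equation}
The wave scattered by the dent is $v=u_1-u_0$. It is defined in $\R\times\Omega_1$, satisfies $\Box v=0$ there, and vanishes for $t<0$. Put
\[
t_0=\inf_{x\in\Omega_1}\tau_v(x)\in[0,+\infty],\qquad t_1=\tau_v(x_1).
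\]

In Section~\ref{sect:Tech} we prove the following for small $\delta$. First, $t_0<\infty$. Second, $v$ is singular at $(t_1,x_1,\theta)$ for some $\theta$ close to $\theta_0$. Third, neither $u_1$ nor $u_0$ is singular at $(t_1,x_1,\theta)$. The last two statements contradict each other, and this proves Proposition~\ref{prop:nowhere}.

\section{Technical lemmas}\label{sect:Tech}

We begin with the two general facts used in the construction.

\begin{lemma}\label{lem:closed}
The set $\CC(K,T,n)$ is closed in $\X$.
\end{lemma}

\begin{proof}
Let $\Phi_m\in\CC(K,T,n)$ tend to $\Phi\in\X$. Let $f_m$ and $u_m$ be the corresponding controls and solutions, with $u_m$ extended by zero to $\R^{1+d}$. The energy estimate gives
\[
\|\partial_tu_m(t)\|^2+\|\nabla u_m(t)\|^2\leq Tn^2\qquad\text{for all }t,
\]
and all the functions $u_m(t)$ are supported in one ball. By Rellich's theorem, along a subsequence $f_m\to f$ weakly and $u_m\to u$ strongly in $L^2((-R,R)\times\R^d)$ for every $R$. The function $f$ is supported in $[0,T]\times K$, and $\|f\|\leq n$.

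The limit $u$ obeys the same energy bound for almost all $t$, and it vanishes for $t<0$ and outside $\overline{\Omega_\Phi}$. As the boundary is smooth, $u(t)\in H_0^1(\Omega_\Phi)$ for almost all $t$. Each compact subset of $\Omega_\Phi$ lies in $\Omega_{\Phi_m}$ for large $m$, so $\Box u=f$ in $\R\times\Omega_\Phi$. By the uniqueness of weak solutions, $u$ is the solution of \eqref{eq:wave}. The bounds \eqref{eq:bounds} pass to the limit by weak lower semicontinuity, and \eqref{eq:norm} does so by strong convergence.
\end{proof}

The next lemma is an elementary relative of the generic properties of reflecting rays studied by Petkov and Stoyanov \cite{PS}.

\begin{lemma}\label{lem:distinct}
Every nonempty open set $\UU\subset\OO(K,T)$ contains an embedding $\Phi$ such that $\Omega_\Phi$ has a regular ray which misses $K$, is longer than $T+2\diam\Omega_\Phi$, and has pairwise distinct reflection points.
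\end{lemma}

\begin{proof}
Take an element of $\UU$ and a ray from the definition of $\OO(K,T)$. Let $L$ be its length. Consider triples $z=(\Phi,x,\theta)$ made of an embedding, an initial point and an initial velocity. For $z$ in a small open neighbourhood $Z$ of the given triple we have $\Phi\in\UU$ and $L>T+2\diam\Omega_\Phi$, and the ray of length $L$ is regular and misses $K$. Its reflection points $y_1(z),\dots,y_m(z)$ are continuous in $z$. It suffices to show that the closed sets
\[
Z_{ij}=\{z\in Z:y_i(z)=y_j(z)\},\qquad i<j,
\]
have empty interior.

Suppose not, and choose $Z_{ij}$ with nonempty interior and with $j-i$ minimal. Consecutive reflection points differ, so $j-i\geq2$. By minimality, the sets $Z_{k,j-1}$ with $i\leq k<j-1$ are nowhere dense. Hence there is an interior point $z$ of $Z_{ij}$ at which $y_{j-1}\notin\{y_i,\dots,y_{j-2}\}$.

Take a ball around $y_{j-1}$ that is disjoint from the part of the ray between $y_i$ and $y_{j-2}$. Deform the domain by a diffeomorphism which is close to the identity, is supported in this ball, fixes $y_{j-1}$, and changes the normal there. By transversality, $y_i,\dots,y_{j-1}$ is still a billiard path in the new domain. However, it now leaves $y_{j-1}$ in a different direction, so its next reflection point is not the old point $y_j=y_i$. Continue this path in both directions. By stability, it is the ray of a triple $z'$ which is arbitrarily close to $z$ and satisfies $y_i(z')\neq y_j(z')$. This contradicts the choice of $z$.
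\end{proof}

We now return to the setting of Subsection~\ref{subs:prop}. The following lemma says that scattering starts as soon as the wave enters the dent. It is a time-dependent variant of Schiffer's uniqueness argument in obstacle scattering (see \cite{LP}).

\begin{lemma}\label{lem:pocket}
We have $u_0=0$ in $(-\infty,t_0)\times P$. Moreover, $t_0<\infty$.
\end{lemma}

\begin{proof}
The energy identities for $i=0,1$ read
\[
\int_{\Omega_i}\big(|\partial_tu_i(t)|^2+|\nabla u_i(t)|^2\big)\,dx=2\operatorname{Re}\int_0^t\!\!\int_{\Omega_i}f\,\overline{\partial_tu_i}\,dx\,ds .
\]
For $t<t_0$ we have $u_0=u_1$ in $\Omega_1$, and $f$ vanishes on $\Omega_0\setminus\Omega_1$ by \eqref{eq:dent}. So the two right-hand sides coincide. Subtracting, we see that $u_0$ has no energy in $\Omega_0\setminus\Omega_1$. Thus $\partial_tu_0=0$ in $(-\infty,t_0)\times P$. Since $u_0=0$ for $t<0$, the first assertion follows.

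Suppose that $t_0=\infty$. Then $v=0$, and $u_0=0$ in $\R\times P$. Let $W$ be a component of $\Omega_0\setminus K$ that meets $P$. By Lemma~\ref{lem:lip}, $u_0=0$ in $\R\times W$. By \eqref{eq:join}, $W$ contains the segment $\gamma((0,\ell])$, and hence a neighbourhood of $x_1$. So $u_1=u_0$ vanishes on this neighbourhood at all times. As $\Omega_1$ is connected, this contradicts \eqref{eq:u1}.
\end{proof}

Next we use the principle behind the microlocal proof of Holmgren's theorem \cite{H71}: the edge of a support carries analytic singularities. The small size of the dent allows us to control their direction.

\begin{lemma}\label{lem:front}
We have $t_1=t_0+\ell+O(\delta)$, and $v$ is singular at $(t_1,x_1,\theta)$ for some $\theta$ with $|\theta-\theta_0|^2\lesssim\delta$.
\end{lemma}

\begin{proof}
The Cauchy data of $v$ vanish at time $t_0$. By \eqref{eq:dent}, $v$ has zero trace on $\partial\Omega_1\setminus B_{C_0\delta}(x_0)$. Finite speed of propagation therefore gives
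\begin{equation}\label{eq:lower}
\tau_v(x)\geq t_0+|x-x_0|-C_0\delta,\qquad x\in\Omega_1 .
\end{equation}
Choose $y\in\Omega_1$ with $\tau_v(y)<t_0+\delta$. Then $|y-x_0|\lesssim\delta$ by \eqref{eq:lower}. The segment from $\gamma(C_0\delta)$ to $x_1$ lies in $\Omega_1$. So, by \eqref{eq:join}, the points $y$ and $x_1$ are joined in $\Omega_1$ by a path of length $\ell+O(\delta)$. Lemma~\ref{lem:lip} gives $t_1\leq t_0+\ell+O(\delta)$, and the opposite inequality follows from \eqref{eq:lower}.

The point $(t_1,x_1)$ belongs to $\supp v$, while the points $(t,x_1)$ with $t<t_1$ do not. Hence in every small ball around $(t_1,x_1)$ the function $v$ vanishes on a nonempty open set without vanishing identically. So $v$ is not real-analytic near $(t_1,x_1)$. By Proposition~\ref{prop:sing}(1), it is singular at $(t_1,x_1,\theta)$ for some $\theta$.

Since $\overline{B_r(x_1)}\subset\Omega_1$, Proposition~\ref{prop:sing}(2) shows that $v$ is also singular at $(t_1-r,x_1-r\theta,\theta)$. In particular, $\tau_v(x_1-r\theta)\leq t_1-r$. Comparing with \eqref{eq:lower}, we get
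\[
|\ell\theta_0-r\theta|\leq\ell-r+O(\delta).
\]
It remains to use the identity $|\ell\theta_0-r\theta|^2=(\ell-r)^2+\ell r|\theta-\theta_0|^2$.
\end{proof}

Fix this $\theta$. Let $\gamma_\theta$ be the ray of $\Omega_0$ with $\gamma_\theta(\ell)=x_1$ and $\gamma_\theta'(\ell)=\theta$. By stability, for small $\delta$ it is regular on $[-a,S]$ and misses $K$. Also $\gamma_\theta=\gamma+o(1)$ on $[-a,S]$ as $\delta\to0$, uniformly in $\kappa$ and $f$. Put
\[
\sigma=t_1-\ell=t_0+O(\delta),\qquad\Gamma(t)=\gamma_\theta(t-\sigma)\quad\text{for }\sigma-a\leq t\leq\sigma+S .
\]
Then $\Gamma(t_1)=x_1$ and $\Gamma'(t_1)=\theta$.

\subsection{The wave $u_1$ is not singular at $(t_1,x_1,\theta)$}
By \eqref{eq:noreturn}, the compact set $\gamma([\ell,S])$ does not contain $x_0$. So for small $\delta$ the ray $\Gamma$ stays outside $\overline{B_{C_0\delta}(x_0)}$ on the interval $[t_1,\sigma+S]$. On this interval it is therefore a regular ray of $\Omega_1$, and $\partial\Omega_1$ is real-analytic near its reflection points. It misses $K$, so $\Box u_1=0$ near its graph.

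Since $t_0\geq0$ and $S>T$, we have $\sigma+S>T$ for small $\delta$. By \eqref{eq:u1}, $u_1$ is real-analytic near the final point $(\sigma+S,\Gamma(\sigma+S))$. The claim now follows from Proposition~\ref{prop:sing}(3).

\subsection{The wave $u_0$ is not singular at $(t_1,x_1,\theta)$}
Let $\tau$ be the arrival time of $u_0$ in $\Omega_0\setminus K$. By Lemma~\ref{lem:pocket}, $\tau\geq t_0$ on $P$. We join a point of $P$ to $\gamma(-\delta)$ using \eqref{eq:join}, continue to $\gamma(-a)$ using \eqref{eq:short}, and then go to $\gamma_\theta(-a)$ along a short segment. For small $\delta$ this path lies in $\Omega_0\setminus K$, and its length is at most $a-c+o(1)$. Lemma~\ref{lem:lip} gives
\[
\tau\big(\Gamma(\sigma-a)\big)\geq t_0-a+c-o(1)>\sigma-a ,
\]
where the last inequality holds for small $\delta$ because $c>0$ is fixed. Thus $u_0$ vanishes near the initial point $(\sigma-a,\Gamma(\sigma-a))$.

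The ray $\Gamma$ is regular in $\Omega_0$ and misses $K$, and the whole boundary of $\Omega_0$ is real-analytic. So the claim follows from Proposition~\ref{prop:sing}(3).

\medskip
By the last two subsections, $v=u_1-u_0$ is not singular at $(t_1,x_1,\theta)$, contrary to Lemma~\ref{lem:front}. Proposition~\ref{prop:nowhere} is proved, and with it Theorem~\ref{thm:main}. \qed

\end{document}
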